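\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\La}{\Lambda}
\newcommand{\av}[1]{\langle #1\rangle}

\title{The Wulff construction for long-range Ising models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study phase coexistence in the ferromagnetic Ising model on $\Z^d$, $d\ge2$, with couplings decaying like $|x|^{-d-s}$. For every $s>0$ and every temperature below the critical one, we prove a large deviation principle for the magnetization profile in a container of size $L$.

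For $s\le1$ a flat interface has infinite energy per unit area. By discarding the interactions below a mesoscopic core radius we obtain explicit rate functions: a fractional perimeter at speed $L^{d-s}$ if $s<1$, and an anisotropic perimeter at speed $L^{d-1}\log L$ if $s=1$. For $s>1$ the speed is $L^{d-1}$ and the rate is given by the surface tension.

As an application, we determine the droplet that forms at fixed magnetization.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
Below the critical temperature, the ferromagnetic Ising model has two pure phases, with magnetizations $\pm m$. When the magnetization in a large container is forced to take an intermediate value, the minority phase is expected to gather in a macroscopic droplet whose shape solves an isoperimetric problem. The derivation of this problem from the microscopic model is known as the Wulff construction. We carry it out for the Hamiltonians
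\begin{equation}\label{ham}
\sum_{\{x,y\}}J(x-y)\,\chi_{\{\sigma_x\ne\sigma_y\}},\qquad J(x)\sim g\Big(\frac{x}{|x|}\Big)\frac1{|x|^{d+s}},
\end{equation}
for all $d\ge2$, all $s>0$ and all temperatures below the critical one.

For nearest-neighbor couplings in the plane, the construction is due to Dobrushin, Koteck\'y and Shlosman \cite{DKS}, and it holds up to the critical temperature \cite{IS}. In higher dimensions it is due to Bodineau \cite{Bo1} and to Cerf and Pisztora \cite{CP}. Their proofs rest on the coarse graining of \cite{Pi}, whose validity up to the critical temperature was settled in \cite{Bo2}. Kac potentials are considered in \cite{ABCP}, and \cite{BIV} is a survey.

Less is known for a fixed power law. Phase separation has been studied in dimension one at low temperature \cite{CMP}. For $d\ge2$ there are low-temperature contour methods \cite{ABEH}, and results on ground states and their relation with fractional perimeters \cite{CDV,DSV}. For long-range percolation, the order of magnitude of related large deviations is studied in \cite{Bi,JKM}. To our knowledge, no Wulff construction for \eqref{ham} was available in dimension $d\ge2$, for any $s$ and any positive temperature. There are two obstacles. The known coarse graining needs finite range, and for $s\le1$ there is no finite surface tension.

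Our way around the second obstacle is the core-radius approach of De Luca, Kubin and Ponsiglione \cite{DKP}. They regularize the kernel in \eqref{ham} below a radius $r$ and prove that, for $s\ge1$, the rescaled nonlocal perimeters $\Gamma$-converge to a local one. For $s=1$ the scaling factor is $|\log r|$, because all dyadic scales between $r$ and $1$ contribute equally. Therefore nothing is lost if the natural core radius $1/L$ of the lattice is enlarged to $L^{-1+o(1)}$, and the same is true for $s<1$. We take the core so large that it absorbs all thermal fluctuations. What remains is a deterministic core-radius perimeter multiplied by $m^2$. In particular, for $J(x)=|x|^{-d-1}$ the droplet is a round ball at every temperature below the critical one.

\vskip5pt
Section \ref{sc:main} contains the main result, Theorem \ref{mainthm}. In Section \ref{sc:core} we adapt the $\Gamma$-convergence result of \cite{DKP} to sets in a container.

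\vskip5pt
Section \ref{sc:tension} deals with $s>1$, where the energy concentrates in the core and the surface tension is not explicit. We show that it can be measured with very weak magnetic fields. A concavity property replaces here the geometric surgery of \cite{Bo1,CP}.

\vskip5pt
In Section \ref{sc:coarse} we remove the first obstacle. For $s\le1$ we merge clusters hierarchically, as Berger \cite{Be} and Biskup \cite{Bi} do for independent percolation. For $s>1$ we extend to infinite range the strategy of Severo \cite{Se}, which combines ideas of \cite{LP,Bo2,BT}.

\vskip5pt
Theorem \ref{mainthm} is proved in Section \ref{sc:proof} and applied to droplets in Section \ref{sc:drop}.

\vskip10pt
{\bf Notation:} We write $|A|$ for cardinality or Lebesgue measure, and $\omega_{d-1}$ for the volume of the unit ball of $\R^{d-1}$. We set $\La_n(x):=\{y\in\Z^d:|y-x|_\infty\le n\}$, $\La_n:=\La_n(0)$, $B_n:=\{y\in\Z^d:|y|<n\}$, and $U_L:=LU\cap\Z^d$ for $U\subset\R^d$. For $\nu\in\mathbb S^{d-1}$ we set $H^+_\nu:=\{x:x\cdot\nu\ge0\}$ and $H^-_\nu:=\{x:x\cdot\nu<0\}$. The reduced boundary of $E$ is $\partial^*E$ and its outer normal is $\nu_E$. Constants $C$ depend only on the model and on the fixed sets under consideration. Constants $c>0$ may also depend on the parameters called $\ep$ and $\beta'$.

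\section{The model and the main result}\label{sc:main}
Let $d\ge2$, $s>0$, and let $g\in C(\mathbb S^{d-1};(0,+\infty))$ be even. Set $k(z):=g(z/|z|)|z|^{-d-s}$. We assume that $J:\Z^d\setminus\{0\}\to(0,+\infty)$ is even and that $J(x)/k(x)\to1$ as $|x|\to\infty$. For disjoint sets we write $J(A,A'):=\sum_{x\in A,y\in A'}J(x-y)$.

The Gibbs measure on a finite set $V\subset\Z^d$ with field $h$ has partition function
\[
Z_V(h):=\sum_{\sigma\in\{\pm1\}^V}\exp\Big(\frac\beta2\sum_{\{x,y\}\subset V}J(x-y)\sigma_x\sigma_y+\sum_{x\in V}h_x\sigma_x\Big).
\]
Plus spins on a set $A\subset V^c$ produce the field $h^A_x:=\frac\beta2J(\{x\},A)$. The fields $\pm h^{V^c}$ give, as $V\uparrow\Z^d$, the pure phases $\mu^\pm$. We set $m=m(\beta):=\mu^+[\sigma_0]$ and $\beta_c:=\inf\{\beta:m(\beta)>0\}$.

Let $\Omega\subset\R^d$ be bounded, open and convex, and let $b\in[0,1]$. We denote by $\mu_L$ the Gibbs measure on $\Omega_L$ with field $b\,h^{\Omega_L^c}$. Thus $b=1$ and $b=0$ are the plus and the free boundary conditions. The profile of $\sigma$ is $u_L(\xi):=\sigma_{\lfloor L\xi\rfloor}$, with $\sigma:=1$ outside $\Omega_L$. It belongs to $X:=\{u\in L^\infty(\Omega):|u|\le1\}$, which is compact in the weak$^*$ topology. We metrize $X$ by $\dist(u,v):=\sum_{j\ge1}2^{-j}|\int f_j(u-v)|$, where $\{f_j\}$ is dense in the unit ball of $C(\overline\Omega)$.

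For $r\ge0$ we set
\[
\LL_r(E,F):=\int_E\int_Fk(x-y)\chi_{\{|x-y|>r\}}\ud y\ud x.
\]
As in \cite{DKP}, we define
\[
\Per^g(E;U):=\int_{\partial^*E\cap U}\varphi^g(\nu_E)\ud\mathcal H^{d-1},\qquad \varphi^g(\nu):=\frac12\int_{\mathbb S^{d-1}}g(\theta)|\theta\cdot\nu|\ud\mathcal H^{d-1}(\theta).
\]
For $s>1$ the surface tension is
\[
\tau(\nu):=\liminf_{n\to\infty}\frac{T_\nu(B_n)}{\omega_{d-1}n^{d-1}},\qquad T_\nu(V):=\log\frac{Z_V(h^{V^c})}{Z_V\big(h^{V^c\cap H^+_\nu}-h^{V^c\cap H^-_\nu}\big)}.
\]
The speed $a_L$ and the energy $\F(E)$ of a set $E\subset\Omega$ are
\[
\begin{array}{lll}
s<1:& a_L:=L^{d-s},&\F(E):=\beta m^2\LL_0(E,\Omega\setminus E)+\beta mb\,\LL_0(E,\Omega^c),\\[3pt]
s=1:& a_L:=L^{d-1}\log L,&\F(E):=\beta m^2\Per^g(E;\Omega)+\beta m\min\{b,m\}\Per^g(E;\partial\Omega),\\[3pt]
s>1:& a_L:=L^{d-1},&\F(E):=\int_{\partial^*E}\tau(\nu_E)\ud\mathcal H^{d-1}.
\end{array}
\]
For $s\ge1$, sets of infinite perimeter have infinite energy. Finally, let $u_E:=m(1-2\chi_E)$. We set $I(u_E):=\F(E)$, and $I:=+\infty$ on the rest of $X$.

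\begin{theorem}\label{mainthm}
Let $d\ge2$, $s>0$ and $\beta>\beta_c$. Let $b\in[0,1]$ if $s\le1$, and $b=1$ if $s>1$. Then $I$ is lower semicontinuous and the following statements hold.
\begin{itemize}
\item[(i)] (Upper bound) For every closed $G\subset X$,
\[\limsup_{L\to\infty}a_L^{-1}\log\mu_L(u_L\in G)\le-\inf_GI.\]
\item[(ii)] (Lower bound) For every open $G\subset X$,
\[\liminf_{L\to\infty}a_L^{-1}\log\mu_L(u_L\in G)\ge-\inf_GI.\]
\end{itemize}
\end{theorem}

\subsection{Preliminary results}
We use the standard Griffiths, FKG and GHS inequalities and the random-cluster representation \cite{Gr}. A set $\omega$ of open edges has weight $2^{\#\text{clusters}}\prod_{e\in\omega}(e^{\beta J_e}-1)$. A field $h\ge0$ corresponds to edges from the sites $x$ to a ghost vertex, with $\beta J_e=2h_x$. The spins are obtained by giving the sign $+$ to the cluster of the ghost and independent fair signs to the other clusters. Let $\Phi_V$ be the random-cluster measure on $V$ without field, and let $\Phi$ be its limit as $V\uparrow\Z^d$.
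\begin{itemize}
\item[(D)] Given all other edges, the edges inside a set $V'$ dominate $\Phi_{V'}$. The same holds with the ghost edges of $V'$ included. Given all other edges, $e$ is closed with probability $e^{-\beta J_e}$ or $2/(1+e^{\beta J_e})$, hence with probability between $e^{-\beta J_e}$ and $e^{-\beta J_e/2}$.
\item[(S)] If $\beta'<\beta$, then $\Phi_V$ dominates $\omega\cup\gamma$, where $\omega$ has law $\Phi_V$ at $\beta'$ and $\gamma$ contains each edge independently with probability $1-e^{-(\beta-\beta')J_e/2}$. This follows by coupling the heat-bath dynamics, since raising $\beta'$ to $\beta$ multiplies both probabilities in (D) by at most $e^{-(\beta-\beta')J_e/2}$.
\item[(R)] By Raoufi's theorem \cite{Ra}, which covers infinite range, the free Gibbs measures converge to $\frac12(\mu^++\mu^-)$, we have $\Phi(0\leftrightarrow\infty)=m$, and $m$ is continuous on $(\beta_c,\infty)$. The infinite cluster is $\Phi$-a.s.\ unique \cite{GKN}.
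\end{itemize}

We call a sequence of events \emph{negligible} if their probabilities $p_L$, under $\mu_L$ coupled with its clusters, satisfy $a_L^{-1}\log p_L\to-\infty$.

\begin{lemma}\label{lm:volume}
Let $U\subset\Omega$ be open and convex and let $\ep>0$. Call a cluster large if it contains the ghost or more than $R$ sites, and small otherwise. For $R$ large enough the following events are negligible:
\begin{itemize}
\item[(a)] $|\sum_{x\in U_L}\sigma_x|\ge(m+\ep)|U_L|$;
\item[(b)] at least $(m+\ep)|U_L|$ sites of $U_L$ lie in large clusters;
\item[(c)] for a fixed bounded function $f$, the sum of $f(x/L)\sigma_x$ over the sites in small clusters exceeds $\ep|U_L|$ in modulus.
\end{itemize}
Moreover, $\{u_L\in G\}$ is negligible if $G$ is closed and disjoint from $X_m:=\{u\in X:|u|\le m\}$.
\end{lemma}

\begin{proof}
Pack $U_L$ with cubes of a fixed side, so large that their mean magnetization with plus boundary conditions is below $m+\ep/2$. Given all other spins, the law in a cube lies between those with minus and plus boundary conditions. By Hoeffding's inequality, (a) has probability at most $e^{-cL^d}$.

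Given clusters as in (b), with probability at least $2^{-1-|\Omega_L|/R}$ all large clusters are plus and the small ones have nonnegative magnetization in $U_L$. This implies (a), so (b) is negligible for large $R$. For (c), apply Hoeffding's inequality given the clusters. The last claim follows from (a) and compactness, since every $u\notin X_m$ has mean of modulus larger than $m$ on some cube.
\end{proof}

\section{Core-radius energies}\label{sc:core}
In this section $s\le1$. For $E\subset\Omega$ and $0<r<1$ we set
\[
\F_r(E):=\frac{\beta m^2\LL_r(E,\Omega\setminus E)+\beta mb\,\LL_r(E,\Omega^c)}{\lambda_s(r)},\qquad\lambda_s(r):=\begin{cases}1&\text{if }s<1,\\|\log r|&\text{if }s=1.\end{cases}
\]
We call $E$ \emph{regular} if it has finite perimeter and, in case $s=1$ and $b>m$, also $\overline E\subset\Omega$. For $s=1$ the next result is a version with container of the anisotropic $\Gamma$-convergence theorem of \cite{DKP}. We give a short proof by mollification and difference quotients, in the spirit of \cite{BBM}.

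\begin{proposition}\label{pr:gamma}
Let $r_n\to0^+$ and $E_n\subset\Omega$.
\begin{itemize}
\item[(i)] (Compactness) If $\F_{r_n}(E_n)$ is bounded, then $\{\chi_{E_n}\}$ is precompact in $L^1$.
\item[(ii)] (Lower bound) If $\chi_{E_n}\to\chi_E$ in $L^1$, then $\liminf_n\F_{r_n}(E_n)\ge\F(E)$.
\item[(iii)] (Upper bound) If $E$ is regular, then $\limsup_{r\to0}\F_r(E)\le\F(E)$. Every $E$ with $\F(E)<\infty$ is the $L^1$ limit of regular sets $F_n$ with $\limsup_n\F(F_n)\le\F(E)$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Since $\LL_r(\Omega,\Omega^c)\le C\lambda_s(r)$, we have $\LL_{r_n}(E_n,E_n^c)\le C\lambda_s(r_n)$. Set $e_n(t):=t^{-d}\int_{t<|z|<2t}|E_n\triangle(E_n+z)|\ud z$. If $\rho_t$ is a mollifier at scale $t$ supported in $\{t<|z|<2t\}$, then
\[
\|\rho_t*\chi_{E_n}-\chi_{E_n}\|_{L^1}+t\|\nabla\rho_t*\chi_{E_n}\|_{L^1}\le Ce_n(t).
\]
If $s<1$, then $e_n(t)\le Ct^s$ for all $t\ge r_n$. If $s=1$, then one of the dyadic scales $t_n\in[r_n,\sqrt{r_n}]$ satisfies $e_n(t_n)\le Ct_n$. In both cases compactness in $BV$ gives the claim.

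(ii) For $s<1$ this is Fatou's lemma. Let $s=1$ and $U\in\{\Omega,\R^d\}$, and set $w(z,E):=\int_{U\cap(U-z)}|\chi_E(x+z)-\chi_E(x)|\ud x$. The substitution $z=r^t\theta$ gives
\begin{equation}\label{scales}
\frac{\LL_r(E,U\setminus E)}{|\log r|}=\frac12\int_0^1\!\!\int_{\mathbb S^{d-1}}g(\theta)\frac{w(r^t\theta,E)}{r^t}\ud\mathcal H^{d-1}(\theta)\ud t+O\Big(\frac1{|\log r|}\Big).
\end{equation}
Difference quotients converge in distributions, so $\liminf_nr_n^{-t}w(r_n^t\theta,E_n)\ge|\partial_\theta\chi_E|(U)$. By Fatou's lemma, the lower limit of \eqref{scales} along $(r_n,E_n)$ is at least $\Per^g(E;U)$. We conclude because, with $b':=\min\{b,m\}$,
\begin{equation}\label{split}
m\LL_r(E,\Omega\setminus E)+b\LL_r(E,\Omega^c)\ge(m-b')\LL_r(E,\Omega\setminus E)+b'\LL_r(E,E^c).
\end{equation}

(iii) Let $s=1$. Since $U$ is convex, $w(z,E)\le|\partial_z\chi_E|(U)$, so the upper limit of \eqref{scales} is at most $\Per^g(E;U)$. For regular $E$ the two sides of \eqref{split} differ by a bounded amount, and the first claim follows. For the second, contract $E$ towards a point of $\Omega$.

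Let $s<1$. Then $\F_r\le\F$. If $\F(E)<\infty$, the mollifications $v_n$ of $\chi_E$ converge in $W^{s,1}(\R^d)$. By the coarea formula, $\int_0^1\F(\Omega\cap\{v_n>t\})\ud t\to\F(E)$. By Fatou's lemma, a suitable level $t$ works along a subsequence.
\end{proof}

\section{The surface tension}\label{sc:tension}
For fields $h^+,h^-\ge0$ on a finite set $V$ we define
\[
D_V(h^+,h^-):=\log\frac{Z_V(h^++h^-)}{Z_V(h^+-h^-)},
\]
which is symmetric in its two arguments. Notice that $T_\nu(V)$ has this form. The next lemma holds for every $s>0$. Its last item is the argument of Lebowitz and Pfister \cite{LP}.

\begin{lemma}\label{lm:D}
The following properties hold.
\begin{itemize}
\item[(i)] $D_V$ is nonnegative, and nondecreasing in $h^+$, $h^-$ and each coupling. In particular, $D_V\ge\sum_iD_{V_i}$ for disjoint sets $V_i\subset V$.
\item[(ii)] $D_V$ is Lipschitz in the fields and couplings for the $\ell^1$ norm, uniformly in $V$.
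\item[(iii)] (Freezing) Let $A^\pm\subset V$ be disjoint and $V':=V\setminus(A^+\cup A^-)$. As $t\to\infty$, $D_V(h^++t\chi_{A^+},h^-+t\chi_{A^-})$ increases to
\[
D_{V'}(h^++h^{A^+},h^-+h^{A^-})+\beta J(A^+,A^-)+2\sum_{A^+}h^-+2\sum_{A^-}h^+.
\]
\item[(iv)] $\partial D_V/\partial h^+_x$ is nonincreasing in $h^+$, and $\sum_xh^+_x\,\partial D_V/\partial h^+_x\le D_V$.
\item[(v)] Let $\beta>\beta_c$ and let $A^\pm$ partition $V^c$. If there are $p$ disjoint nearest-neighbor paths from $A^-$ to $A^+$ through $V$, then $D_V(h^{A^+},h^{A^-})\ge cp$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\av\cdot'$ and $\av\cdot$ be the expectations with fields $h^++h^-$ and $h^+-h^-$, and let $\sigma'$ and $\sigma$ be independent samples of them. By Ginibre's inequality \cite{Gi}, products of factors $\sigma'_x\pm\sigma_x$ have nonnegative mean. Hence $\av{\sigma_x}'\ge|\av{\sigma_x}|$ and
\begin{equation}\label{ginibre}
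\av{\sigma_x\sigma_y}'-\av{\sigma_x\sigma_y}\ge\big|\av{\sigma_x}'\av{\sigma_y}-\av{\sigma_y}'\av{\sigma_x}\big|.
\end{equation}
Differentiating $D_V$ gives (i) and (ii), and (iii) is then a direct computation.

For (iv) we use the variables of Ellis and Monroe \cite{EM}. Take further independent copies $\tilde\sigma'$, $\tilde\sigma$, and set
\[
\alpha^{1,2}:=\tfrac12\big[(\sigma'+\tilde\sigma')\pm(\sigma+\tilde\sigma)\big],\qquad\alpha^{3,4}:=\tfrac12\big[(\sigma-\tilde\sigma)\pm(\sigma'-\tilde\sigma')\big].
\]
This change of variables is orthogonal, and the field terms become $2h^+\alpha^1+2h^-\alpha^2$. At each site, $\alpha$ ranges over the vectors $\pm2e_i$ and the sign vectors with product $1$, so every monomial in $\alpha$ has nonnegative sum. Expanding the exponential, we see that every monomial has nonnegative mean. Therefore the covariances satisfy
\[
\frac{\partial^2D_V}{\partial h^+_x\partial h^+_y}=\av{\sigma_x;\sigma_y}'-\av{\sigma_x;\sigma_y}=-\mathbb E\big[\alpha^3_x\alpha^4_y+\alpha^4_x\alpha^3_y\big]\le0.
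\]
In particular $t\mapsto D_V(th^+,h^-)$ is concave. It vanishes at $t=0$, and (iv) follows.

In (v), set $q_x:=\av{\sigma_x}/\av{\sigma_x}'$ on $V$ and $q:=\pm1$ on $A^\pm$. Here $\av{\sigma_x}'\ge m$, and \eqref{ginibre} also holds if one of the sites is a boundary spin. Thus
\[
\frac{\mathrm d}{\mathrm d\beta}D_V(h^{A^+},h^{A^-})\ge\frac{m^2}2\sum_{\{x,y\}\cap V\ne\emptyset}J(x-y)|q_x-q_y|\ge m(\beta)^2\,p\min_iJ(e_i).
\]
It remains to integrate from $\beta_c$.
\end{proof}

In the rest of this section $s>1$. If $A$ consists of the lattice points of a convex set of diameter at most $n$, then $|A\setminus(A+z)|\le C|z|n^{d-1}$. Hence
\begin{equation}\label{tail}
\sum_{x\in A,\ y\notin A,\ |x-y|>W}J(x-y)\le CW^{1-s}n^{d-1}\qquad\text{for }W\ge1.
\end{equation}
The same holds for unions and differences of a bounded number of such sets. We compare $T_\nu(B_n)$ with the cost of an interface imposed by a weak field,
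\[
S_{n,K}(\nu):=D_{B_n}\Big(\frac Kn\chi_{H^+_\nu},\frac Kn\chi_{H^-_\nu}\Big).
\]

\begin{lemma}\label{lm:hard}
For every $\ep>0$ there is $K$ such that $T_\nu(B_n)\le S_{n,K}(\nu)+\ep n^{d-1}$ for all $\nu$ and all large $n$.
\end{lemma}

\begin{proof}
Freezing all sites shows that $D_{B_n}(h^+,h^-)\le Cn^{d-1}$ whenever $h^\pm$ are supported in $H^\pm_\nu$. For the fields defining $S_{n,K}(\nu)$, Lemma \ref{lm:D}(iv) then gives
\[
\sum_{x\in B_n\cap H^+_\nu}\frac{\partial D_{B_n}}{\partial h^+_x}\le\frac{Cn^d}K.
\]
Fix $W\ge1$ and $\delta\in(0,\frac12)$. The set $(B_n\setminus B_{(1-\delta)n})\cap H^+_\nu$ contains $\lfloor\delta n/W\rfloor$ disjoint half shells of thickness $W$. On one of them, say $\Sigma^+$, the sum above is at most $CWn^{d-1}/(K\delta)$.

Add $t\chi_{\Sigma^+}$ to $h^+$. By Lemma \ref{lm:D}(iv), the $t$-derivative of $D_{B_n}$ is at most $CWn^{d-1}/(K\delta)$. It is also at most $\sum_{\Sigma^+}(1-\av{\sigma_x})\le CWn^{d-1}e^{-2t}$. Integrating the geometric mean of these bounds, we see that freezing $\Sigma^+$ increases $D_{B_n}$ by at most $CW(K\delta)^{-1/2}n^{d-1}$. With $\Sigma^+$ frozen, we choose and freeze a half shell $\Sigma^-\subset H^-_\nu$ in the same way.

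Let $V$ be the union of the two half balls enclosed by $\Sigma^\pm$. By Lemma \ref{lm:D}(i),(iii),
\[
D_V(h^{\Sigma^+},h^{\Sigma^-})\le S_{n,K}(\nu)+CW(K\delta)^{-1/2}n^{d-1}.
\]
By Lemma \ref{lm:D}(ii), the left-hand side differs from $T_\nu(V)$ by at most $CJ(V,(V\cup\Sigma^+\cup\Sigma^-)^c)$. Freezing $A^\pm:=(B_n\setminus V)\cap H^\pm_\nu$ gives
\[
T_\nu(B_n)\le T_\nu(V)+\beta J(A^+,H^-_\nu\cap\Z^d)+\beta J(A^-,H^+_\nu\cap\Z^d).
\]
In these three sums of couplings, the edges longer than $W$ are controlled by \eqref{tail}. The others have an endpoint within distance $W$ of $\partial H^+_\nu$ and of $B_n\setminus B_{(1-\delta)n}$, and there are at most $CW\delta n^{d-1}$ such sites. The total error is thus at most $C(W^{1-s}+W\delta+W(K\delta)^{-1/2})n^{d-1}$. Choose $W$, then $\delta$, then $K$.
\end{proof}

\begin{lemma}\label{lm:tile}
Let $K>0$ and let $E$ be a polyhedron with $\overline E\subset\Omega$. Then
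\[
\limsup_{L\to\infty}L^{1-d}D_{\Omega_L}\Big(h^{\Omega_L^c}+\frac KL\chi_{E_L^c},\frac KL\chi_{E_L}\Big)\le\F(E).
\]
Moreover, $\limsup_nn^{1-d}S_{n,K}(\nu)\le\omega_{d-1}\tau(\nu)$.
\end{lemma}

\begin{proof}
Fix $\ep>0$ and $W\ge4d$. For a face with normal $\nu$, call a radius $n$ admissible if $T_\nu(B_n)\le(\tau(\nu)+\ep)\omega_{d-1}n^{d-1}$. We place balls $x_i+B_{n_i}$ with admissible radii along the faces of $LE$. Their centers are lattice points within distance $d$ of the face. The balls keep a distance larger than $W$ from each other and from the other faces.

Admissible radii are unbounded, and each new, much smaller radius covers a fixed fraction of what is left. So finitely many widely separated radii, independent of $L$, suffice to achieve the following for large $L$: at most $\ep L^{d-1}$ sites are within distance $3W$ of the uncovered part of $\partial(LE)$.

Freeze all sites outside the balls, with sign $-$ in $LE$ and $+$ elsewhere. By Lemma \ref{lm:D}(ii),(iii), the quantity to be estimated is at most $\sum_iT_{\nu_i}(B_{n_i})$ plus $C$ times the sum of three errors:
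\begin{itemize}
\item the couplings longer than $W$ that leave a ball or $E_L$, which total at most $CW^{1-s}L^{d-1}$ by \eqref{tail};
\item the couplings of the $\ep L^{d-1}$ sites above, which total at most $C\ep L^{d-1}$;
\item the field $K/L$ on the balls, and the boundary field on the balls and on $E_L$, which total $O(L^{d-2}+L^{d-s})$.
\end{itemize}
Since $\sum_iT_{\nu_i}(B_{n_i})\le(\F(E)+C\ep)L^{d-1}$, the first claim follows. The second is proved in the same way, with the equatorial disc of $B_n$ as the only face.
\end{proof}

\begin{proposition}\label{pr:tau}
The lower limit defining $\tau$ is a limit, and $\tau$ is continuous and positive.
\end{proposition}

\begin{proof}
The two lemmas show that the limit exists and that $\omega_{d-1}\tau$ is within $\ep$ of $\liminf_nn^{1-d}S_{n,K}$, uniformly in $\nu$. The latter function is Lipschitz by Lemma \ref{lm:D}(ii). Positivity follows from Lemma \ref{lm:D}(v).
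\end{proof}

\section{Coarse graining}\label{sc:coarse}
\begin{theorem}\label{th:giant}
Let $\beta>\beta_c$ and $\ep>0$. Set $\kappa:=\frac14$ if $s\le1$, and $\kappa:=d-1$ if $s>1$. There is $c>0$ such that every lattice cube $Q$ of sufficiently large side $N$ satisfies
\[
\Phi_Q\big(\text{no cluster has at least }(m-\ep)N^d\text{ sites}\big)\le\exp(-cN^\kappa).
\]
\end{theorem}

It is enough to prove this with $C\ep$ in place of $\ep$. By (R) we can fix $\beta'\in(\beta_c,\beta)$ with $m(\beta')>m-\ep$. Let $\omega$ and $\gamma$ be as in (S).

\subsection{Proof of Theorem \ref{th:giant} for $s\le1$}
\emph{Step 1.} We show that, for large dyadic $N$, the largest cluster has expected size at least $(m-C\ep)N^d$.

Let $M$ be a large power of $2$. In each dyadic cube $P\subset Q$ of side $M$, choose a largest set $C_P\subset P$ contained in a single cluster of $\omega$. In infinite volume its expected size would be at least $m(\beta')M^d$, by (R). This size is an increasing limit of local increasing functions. So by (D) its mean is at least $(m-\ep)M^d$ for all $P$ beyond a fixed distance from the boundary of $Q$.

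Let now $P$ have side $2t\ge2M$. Among the sets associated with its $2^d$ children, keep those with at least $t^{d-1/4}$ sites. Let $C_P$ be their union if they are pairwise joined by edges of $\gamma$, and let $C_P:=\emptyset$ otherwise. These edges have not been examined before, and each pair has total coupling at least $ct^{d-s-1/2}\ge ct^{1/2}$. The expected density thus drops by at most $t^{-1/4}+4^de^{-c\sqrt t}$, with $c$ independent of $M$. For large $M$, the sum over dyadic $t\ge M$ is less than $\ep$. Since $C_Q$ lies in one cluster of $\omega\cup\gamma$, the claim follows from (S).

\emph{Step 2.} For general $N$, pack $Q$ with cubes of dyadic side $n\in[N^{7/8},2N^{7/8})$. By (D), Step 1 and Hoeffding's inequality, their largest internal clusters contain in total $(m-C\ep)N^d$ sites or more, except with probability $\exp(-c(N/n)^d)$. Discard those with fewer than $\ep n^d$ sites. By (D), the others are pairwise joined, except with probability $N^{2d}\exp(-cn^{2d}N^{-d-s})$. Since $(N/n)^d\ge cN^{1/4}$ and $n^{2d}N^{-d-s}\ge N^{1/2}$, the proof is complete.\qed

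\subsection{Proof of Theorem \ref{th:giant} for $s>1$}
The next two lemmas hold at every $\beta>\beta_c$, and will be applied at $\beta'$.

\begin{lemma}\label{lm:disc}
Let $\mathcal D$ be the event that no open path joins $\La_{2n}$ to $\La_{6n}^c$. Then $\Phi_{\La_{8n}}(\mathcal D)\le\exp(-cn^{d-1})$ for large $n$.
\end{lemma}

\begin{proof}
Fix an integer $W$ and set $\Sigma^-:=\La_n\setminus\La_{n-W}$, $\Sigma^+:=\La_{7n+W}\setminus\La_{7n}$ and $\Sigma:=\Sigma^+\cup\Sigma^-$. Let $\mathbb P_t$ be the joint law of spins and clusters in $\La_{8n}$ with field $t\chi_\Sigma$. Paths in the definition of $\mathcal D$ do not use the ghost. We have
\begin{equation}\label{deriv}
-\frac{\mathrm d}{\mathrm dt}\log\mathbb P_t(\mathcal D)=\sum_{x\in\Sigma}\big(\mathbb E_t[\sigma_x]-\mathbb E_t[\sigma_x\,|\,\mathcal D]\big).
\end{equation}
For $x\in\Sigma$, the event $\mathcal D$ does not depend on the edges inside $\La_{n/2}(x)$. By (D), the summand is at most the difference $\Delta_x$ between the means of $\sigma_x$ in $\La_{n/2}(x)$, with field $t\chi_\Sigma$, under plus and free boundary conditions. Clearly $\Delta_x\le1-\tanh t$.

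We claim that $\max_x\Delta_x\to0$ as $n\to\infty$, for every $t>0$. Fix $\lambda>0$ and an integer $p\ge\lambda/t$, and choose $P\subset\Sigma\cap\La_p(x)$ with $p$ sites. By GHS, $\Delta_x$ can only increase if the field is lowered to $\lambda\chi_P/p$. Let $\bar\sigma$ be the mean spin in $P$. By (R), the difference is then at most
\[
2\,\mu^-[e^{\lambda\bar\sigma}]\big/\mu^+[e^{\lambda\bar\sigma}]+o(1)\qquad\text{as }n\to\infty,
\]
uniformly over the finitely many sets $P-x$. Covariances under $\mu^\pm$ vanish at infinity, so the ratio tends to $e^{-2\lambda m}$ as $p\to\infty$, uniformly in $P$. Since $\lambda$ is arbitrary, the claim follows.

Integrating \eqref{deriv} gives $\log\mathbb P_0(\mathcal D)\le\log\mathbb P_\infty(\mathcal D)+o(n^{d-1})$. On $\mathcal D$ the shells $\Sigma^\pm$ are not connected. The $\mathbb P_\infty$-probability of the latter event is the ratio of the partition functions with the shells frozen to opposite and to equal signs. With $V:=\La_{7n}\setminus\La_n$, Lemma \ref{lm:D} and \eqref{tail} therefore give
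\begin{align*}
-\log\mathbb P_\infty(\mathcal D)\ge D_V(h^{\Sigma^+},h^{\Sigma^-})&\ge D_V(h^{\La_{7n}^c},h^{\La_n})-CW^{1-s}n^{d-1}\\
&\ge(c-CW^{1-s})n^{d-1}.
\end{align*}
It remains to choose $W$ large.
\end{proof}

Fix $a\in(1/s,1)$ and call an edge \emph{short} if its length is at most $n^a$. Let $\A_{x,j}$ be the event that an open path of short edges joins $\La_j(x)$ to $\La_n(x)^c$. It is increasing and depends only on the edges inside $\La_{2n}(x)$.

\begin{lemma}\label{lm:arms}
There is $j_0$ such that $\Phi_{\La_{12n}}(\A_{0,j})\ge1-e^{-cj}$ for large $n$ and $j_0\le j\le\sqrt n$. Moreover, $\liminf_n\Phi_{\La_{12n}}(\A_{0,0})\ge m$.
\end{lemma}

\begin{proof}
Let $q:=1-\Phi_{\La_{12n}}(\A_{0,j})$. Cover the shell $\La_{4n+j/2}\setminus\La_{4n}$ by at most $C(n/j)^{d-1}$ cubes $\La_j(x_i)$ with $|x_i|_\infty=4n$. Since $\La_{8n}\subset\La_{12n}(x_i)$, each $\A_{x_i,j}$ fails with $\Phi_{\La_{8n}}$-probability at least $q$. The event $\mathcal D$ occurs if all of them fail, all edges jumping over the shell are closed, and all edges that are not short are closed. By FKG, (D) and \eqref{tail},
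\[
q^{C(n/j)^{d-1}}\exp\big(-Cj^{1-s}n^{d-1}-Cn^{d-as}\big)\le\Phi_{\La_{8n}}(\mathcal D).
\]
The first claim now follows from Lemma \ref{lm:disc}.

Let $\mathcal U$ be the event that each site of $\La_j$ is either connected to $0$ inside $\La_R$ or has its cluster contained in $\La_R$. By (R), $\liminf_{R\to\infty}\Phi(\mathcal U)\ge m$. This event depends only on the edges touching $\La_R$, and $J$ is summable, so $\Phi_{\La_{12n}}(\mathcal U)\to\Phi(\mathcal U)$. For large $n$ we have $\mathcal U\cap\A_{0,j}\subset\A_{0,0}$. Let $n$, $R$ and $j$ tend to infinity, in this order.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:giant} for $s>1$]
Let $n$ be a large multiple of $8$ and $j:=\lceil\log^2n\rceil$. The events $\A_{x,j}$ now refer to $\omega$. An \emph{arm} at $z$ is a cluster of short $\omega$-edges in $\La_{3n}(z)$ that is not contained in $\La_{n/2}(z)$. We call $z$ \emph{good} if
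\begin{itemize}
\item[(G1)] $\A_{x,j}$ occurs for all $x\in\La_{n/2}(z)$;
\item[(G2)] all arms at $z$ meeting $\La_{n/4}(z)$ are connected by $\omega\cup\gamma$ inside $\La_{3n}(z)$.
\end{itemize}

\emph{Step 1.} We show that, given all edges not inside $\La_{13n}(z)\subset Q$, the site $z$ is good with probability $1-o(1)$ as $n\to\infty$. For (G1) this follows from (D) and Lemma \ref{lm:arms}. For (G2) we argue as in \cite{BT}. Take $z=0$ and fix $\omega$ satisfying (G1). Then every site of $\La_{n/2}$ is within $\ell^\infty$-distance $j$ of an arm.

Set $i_*:=\lceil d\log_2(7n)\rceil$ and $V_i:=\La_{n/2-in/(4i_*)}$ for $0\le i\le i_*$. At stage $i$, group the arms into classes, by joining two arms whenever an edge of $\gamma$ inside $V_0\setminus V_i$ links them. Let $N_i$ be the number of classes meeting $V_i$.

Suppose that at least two classes of stage $i$ meet $V_{i+1}$, and let $\mathcal C$ be one of them. The set $V_i\setminus V_{i+1}$ contains $cn^{1-a}/i_*$ disjoint shells of thickness $3n^a$. The middle third of each shell is connected, and it meets both $\mathcal C$ and another class. Follow a nearest-neighbor path between them in this middle third, and assign to each of its sites a closest site belonging to an arm. This produces two sites of the shell at distance at most $Cj$, one in $\mathcal C$ and one in another class. The edge between them lies in $\gamma$ with probability at least $cj^{-d-s}$, independently for different shells and of the previous stages.

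Hence, except with probability $(7n)^d\exp(-cn^{1-a}j^{-d-s}/i_*)$, every class meeting $V_{i+1}$ merges with another class meeting $V_i$. So with probability $1-o(1)$ we have $N_{i+1}\le\max\{1,N_i/2\}$ for all $i$. Since $N_0\le(7n)^d$, we get $N_{i_*}\le1$, which implies (G2).

\emph{Step 2.} Consider the sites $z\in\frac n8\Z^d$ with $\La_{13n}(z)\subset Q$. By Step 1 and \cite{LSS}, the good ones dominate a Bernoulli site percolation whose parameter tends to $1$ as $n\to\infty$. By \cite[Theorem 1.1]{DP}, if this parameter is close enough to $1$, a box of side $t$ contains an open cluster of density $1-\ep$, except with probability $e^{-ct^{d-1}}$. Fix $n$ accordingly, and so large that $\Phi_{\La_{12n}}(\A_{0,0})>m-\ep$ at $\beta'$. Except with probability $e^{-cN^{d-1}}$, there is then a connected set of good sites $z$ whose cubes $\La_{n/4}(z)$ cover $(1-2\ep)N^d$ sites.

If $z$ and $z'$ are adjacent and good, a path realizing $\A_{z,j}$ belongs to an arm as in (G2) for both of them. Hence all covered sites $x$ for which $\A_{x,0}$ occurs lie in one cluster of $\omega\cup\gamma$.

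Finally, consider the sites $x$ with $\La_{12n}(x)\subset Q$. Within each residue class modulo $25n$, the events $\A_{x,0}$ dominate independent events of probability $m-\ep$, by (D). So at least $(m-2\ep)N^d$ of them occur in total, except with probability $e^{-cN^d}$. The cluster above then has at least $(m-4\ep)N^d$ sites, and (S) concludes the proof.
\end{proof}

\section{Proof of the large deviation principle}\label{sc:proof}
For $u\in X$ set
\[
I_*(u):=-\lim_{\delta\to0}\limsup_{L\to\infty}a_L^{-1}\log\mu_L\big(\dist(u_L,u)<\delta\big),
\]
and define $I^*\ge I_*$ in the same way with the lower limit. Both functions are lower semicontinuous. Since $X$ is compact, Theorem \ref{mainthm} follows from the inequalities $I\le I_*$ and $I^*\le I$.

\subsection{Proof of the upper bound for $s\le1$}
Fix $\ep\in(0,m)$. We choose the block size, the number of tolerated defects and the core radius as
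\[
\ell:=2^{\lceil\sqrt{\log L}\rceil},\qquad N:=\Big\lceil\frac{a_L}{\log^2L}\Big\rceil,\qquad r:=\frac{\ell^{2d/s}}L.
\]
Notice that $r\to0$ and $L^{d-s}\lambda_s(r)/a_L\to1$.

\emph{Step 1: few defects.} A block is a cube $\ell(z+[0,1)^d)$, $z\in\Z^d$, contained in $L\Omega$. A block $Q$ is good if its internal edges connect a set $C_Q$ of $\lceil(m-\ep)\ell^d\rceil$ sites, which we select as a function of those edges. A \emph{defect} is a block that is not good, or a pair of adjacent good blocks with no open edge between their sets $C_Q$. For such a pair the total coupling is at least $c\ell^{d-s}$. By (D) and Theorem \ref{th:giant}, having $N$ or more defects has probability at most $(CL^d)^N\exp(-c\ell^{1/4}N)$, and is therefore negligible. From now on we exclude this event.

Label each good block by the spin of $C_Q$, and the other blocks by $0$. Join adjacent good blocks that do not form a defect. Every resulting component touches a defect or one of the $O((L/\ell)^{d-1})$ blocks next to the boundary. So there are at most $CN$ components, and the sets $C_Q$ lie in at most $CN$ clusters. The number of possible labelings is at most
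\begin{equation}\label{entropy}
(CL^d)^N2^{CN}=e^{o(a_L)}.
\end{equation}
Let $E\subset\Omega$ be the union of the blocks labeled $-1$, rescaled by $1/L$.

\emph{Step 2: the profile is close to $u_E$.} The part of $L\Omega$ outside the good blocks has volume at most $CN\ell^d=o(L^d)$. By Lemma \ref{lm:volume}(b), up to a negligible event, at most $C\ep L^d$ sites of large clusters lie outside the sets $C_Q$. Apply Lemma \ref{lm:volume}(c) to finitely many of the functions $f_j$, which are almost constant on rescaled blocks. We obtain, up to a negligible event,
\begin{equation}\label{close}
\dist(u_L,u_E)\le C\ep.
\end{equation}

\emph{Step 3: the cost of a labeling.} Fix a labeling. Let $\Gamma$ be the set of edges that join a set $C_Q$ labeled $-1$ to one labeled $+1$ or to the ghost. It is determined by the labeling and by the edges inside the blocks. If the labeling occurs, all edges of $\Gamma$ are closed.

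Opening a subset $\Gamma'\subset\Gamma$ lowers the number of clusters by at most $CN$, and so multiplies the weight by at least $2^{-CN}\prod_{e\in\Gamma'}(e^{\beta J_e}-1)$. The map $(\omega,\Gamma')\mapsto\omega\cup\Gamma'$ is injective. Summing over $\Gamma'$, we see that the probability of the labeling is at most
\begin{equation}\label{peierls}
2^{CN}\exp\Big(-\beta\min\sum_{e\in\Gamma}J_e\Big),
\end{equation}
where the minimum is over the possible sets $C_Q$.

All terms of this sum are nonnegative, so we may discard the interactions within distance $rL$. Since $rL/\ell\to\infty$, beyond this distance $J$ and $k$ agree and are constant on pairs of blocks, up to a factor $1+o(1)$. There, each $C_Q$ can be replaced by the uniform density $m-\ep$ on $Q$. The volume $CN\ell^d$ lost in the blocks that are not good and along the boundary has total interaction at most
\[
CN\ell^d(rL)^{-s}=CN\ell^{-d}=o(a_L)
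\]
beyond the core. Therefore, uniformly in the labeling,
\begin{equation}\label{cost}
\beta\sum_{e\in\Gamma}J_e\ge(1-o(1))\Big(1-\frac\ep m\Big)^2a_L\F_r(E)-o(a_L).
\end{equation}

\emph{Step 4.} By \eqref{entropy}--\eqref{cost},
\[
I_*(u)\ge\Big(1-\frac\ep m\Big)^2\liminf_{L\to\infty}\ \inf\big\{\F_r(E):\dist(u_E,u)\le C\ep\big\}.
\]
If $I_*(u)<\infty$, letting $\ep\to0$ gives $r_n\to0$ and sets $E_n$ with $u_{E_n}\to u$ in $X$ and $\limsup_n\F_{r_n}(E_n)\le I_*(u)$. By Proposition \ref{pr:gamma}(i),(ii), $u=u_E$ for a set $E$ with $\F(E)\le I_*(u)$.\qed

\subsection{Proof of the upper bound for $s>1$}
Let $I_*(u)<\infty$. Then $u\in X_m$ by Lemma \ref{lm:volume}.

\emph{Step 1: $u=u_E$ for a set of finite perimeter.} Let $Q^1,\dots,Q^p\subset\Omega$ be disjoint cubes of side $t$ on which the mean of $u$ has modulus less than $m-5\ep$. If $Q^i_L$ contains an internal cluster of density $m-\ep$, then by Lemma \ref{lm:volume} its mean spin has modulus at least $m-4\ep$, up to a negligible event. So no $Q^i_L$ contains such a cluster when $u_L$ is close to $u$. By (D) and Theorem \ref{th:giant},
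\begin{equation}\label{count}
c\,p\,t^{d-1}\le I_*(u).
\end{equation}
Letting $t\to0$ and then $\ep\to0$, Lebesgue's differentiation theorem gives $|u|=m$ a.e., that is, $u=u_E$.

As in the compactness proof of \cite{DKP}, let $E^t$ be the union of the cubes of a grid of side $t$ in which $E$ has density at least $\frac12$. Each face of $\partial E^t$ lies in a cube of side $2t$ in which $E$ has density between $2^{-d-1}$ and $1-2^{-d-1}$. These cubes have bounded overlap. By \eqref{count} with a fixed small $\ep$, the quantity $\limsup_{t\to0}\Per(E^t;\Omega')$ is bounded uniformly in $\Omega'\Subset\Omega$. Hence $E$ has finite perimeter.

\emph{Step 2.} Fix $\ep>0$ and take $K$ from Lemma \ref{lm:hard}. By De Giorgi's structure theorem and the Vitali--Besicovitch theorem, there are finitely many disjoint balls $B^i$, with centers $x_i\in\partial^*E$ and radii $r_i$, such that
\[
|B^i\cap(E\triangle(x_i+H^-_{\nu_i}))|\le\frac{\ep r_i^d}K,\qquad\sum_i\omega_{d-1}r_i^{d-1}\tau(\nu_i)\ge\F(E)-\ep,\qquad\sum_ir_i^{d-1}\le C,
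\]
where $\nu_i:=\nu_E(x_i)$. Let $h^\pm:=K/(Lr_i)$ on the sites of $\Omega_L$ in $L(B^i\cap(x_i+H^\pm_{\nu_i}))$, and $h^\pm:=0$ elsewhere. Set $\Theta:=m\sum_x(h^+_x+h^-_x)$.

If $u_L$ is close enough to $u_E$, then $\sum(h^+-h^-)\sigma\ge\Theta-C\ep L^{d-1}$. By Lemma \ref{lm:volume}(a), $\log\mu_L[e^{\sum(h^++h^-)\sigma}]\le\Theta+o(L^{d-1})$. Moreover, by the definition of $D$,
\begin{equation}\label{laplace}
\mu_L\big[e^{\sum(h^+-h^-)\sigma}\big]=e^{-D_L}\mu_L\big[e^{\sum(h^++h^-)\sigma}\big],\qquad D_L:=D_{\Omega_L}(b\,h^{\Omega_L^c}+h^+,h^-).
\end{equation}
Markov's inequality gives $I_*(u)\ge\liminf_LL^{1-d}D_L-C\ep$.

Since $b=1$, the sites of the balls outside $\Omega_L$ are frozen to $+1$. By Lemma \ref{lm:D}(i),(iii), $D_L$ decreases if we release them, keeping the field $K/(Lr_i)$ on the plus halves, and then retain only the decoupled balls. The field $h^-$ that is missing outside $\Omega_L$ totals at most $C\ep L^{d-1}$. After rounding the centers to lattice points, Lemma \ref{lm:D}(ii) gives
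\[
D_L\ge\sum_iS_{n_i,K}(\nu_i)-C\ep L^{d-1},\qquad n_i:=\lfloor Lr_i\rfloor-d.
\]
By Lemma \ref{lm:hard}, $I_*(u)\ge\F(E)-C\ep$.\qed

\subsection{Proof of the lower bound}
Since $I^*$ is lower semicontinuous, it suffices to prove $I^*(u_E)\le\F(E)$ on a class of sets that is dense in energy. For $s\le1$ we take regular sets. For $s>1$ we take polyhedra with closure in $\Omega$, which are dense by the convexity of $\Omega$, Proposition \ref{pr:tau} and Reshetnyak's continuity theorem.

For $s>1$ let $A:=E_L$. For $s\le1$ let $A$ consist of the sites $x\in\Omega_L$ such that $LE$ fills at least half of the cell $x+[0,1)^d$. In both cases the union of the cells of $A$ differs from $LE$ by a volume $O(L^{d-1})$; for $s\le1$ this follows from the relative isoperimetric inequality. Given $K>0$, set
\[
h^-:=Ka_LL^{-d}\chi_A,\qquad h^+:=Ka_LL^{-d}\chi_{\Omega_L\setminus A},
\]
and let $D_L$ be as in \eqref{laplace}.

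\emph{Step 1.} We claim that $\limsup_LD_L/a_L\le\F(E)$. For $s>1$ this is Lemma \ref{lm:tile}. For $s\le1$ we flip the spins in $A$, as in \cite{BCK}. Jensen's inequality gives
\[
D_L\le\beta\sum_{x\in A,\ y\in\Omega_L\setminus A}J(x-y)\av{\sigma_x\sigma_y}'+\beta b\sum_{x\in A,\ y\notin\Omega_L}J(x-y)\av{\sigma_x}',
\]
where $\av\cdot'$ has field $b\,h^{\Omega_L^c}+h^++h^-$. Fix $\ep>0$. By Griffiths' inequality, these correlations increase if we impose plus spins outside large fixed cubes around $x$ and $y$. Since $h^\pm\to0$, there is $R$ such that, for large $L$,
\[
\av{\sigma_x}'\le m+\ep,\qquad\av{\sigma_x\sigma_y}'\le m^2+\ep
\]
whenever the sites are farther than $R$ from $\Omega_L^c$ and from each other. The remaining terms contribute $O(L^{d-1})=o(a_L)$, and so does the difference between $A$ and $LE$. Taking $R$ so large that $J$ is close to $k$ beyond distance $R$, we get $D_L\le(1+C\ep)a_L\F_{1/L}(E)+o(a_L)$. The claim follows from Proposition \ref{pr:gamma}(iii).

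\emph{Step 2.} The zeros of $I$ are the constant $m$ and, if $b=0$, the constant $-m$. By the upper bound, and by symmetry if $b=0$, every neighborhood of $m$ has probability at least $\frac13$ for large $L$. Set $\Psi(u):=\int_\Omega(1-2\chi_E)u-m|\Omega|$. By \eqref{laplace} and Step 1,
\begin{equation}\label{tilt}
\mu_L\big[e^{Ka_L\Psi(u_L)}\big]\ge e^{-(\F(E)+o(1))a_L}.
\end{equation}
On $X_m$ we have $\Psi\le0$, with equality only at $u_E$. Given an open set $G\ni u_E$, there is thus $\theta>0$, independent of $K$, with $\Psi<-\theta$ on $X_m\setminus G$. The closed sets $\{\Psi\ge-\theta\}\setminus G$ and $\{\Psi\ge\ep/K\}$ are negligible by Lemma \ref{lm:volume}. Hence the left-hand side of \eqref{tilt} is at most $e^{\ep a_L}\mu_L(u_L\in G)+2e^{-K\theta a_L}$ for large $L$. Choosing $K>\F(E)/\theta$ and letting $\ep\to0$, we obtain $I^*(u_E)\le\F(E)$. This completes the proof of Theorem \ref{mainthm}.\qed

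\section{Application to droplets at fixed magnetization}\label{sc:drop}
\begin{theorem}\label{th:drop}
Under the assumptions of Theorem \ref{mainthm}, let $0<v<|\Omega|$. Let $M_L$ be integers with the parity of $|\Omega_L|$ such that $M_L/L^d\to m(|\Omega|-2v)$. Then
\begin{equation}\label{canonical}
\lim_{L\to\infty}\frac1{a_L}\log\mu_L\Big(\sum_{x\in\Omega_L}\sigma_x=M_L\Big)=-\min\{\F(E):E\subset\Omega,\ |E|=v\}.
\end{equation}
Moreover, if an open set $G$ contains $u_E$ for all minimizers $E$, then $\mu_L(u_L\notin G\,|\,\sum\sigma_x=M_L)$ tends to zero exponentially in $a_L$.
\end{theorem}

\begin{proof}
The minimum exists because $I$ is lower semicontinuous on the compact space $X$. Theorem \ref{mainthm}(i) gives the upper bound in \eqref{canonical}. It also gives the last claim, once the lower bound is known.

Let $E$ be a minimizer. For small $\rho>0$ choose cubes $Q^\pm\subset\Omega$ of side $\rho$ on which $\pm u_E$ has mean larger than $m/2$. Suppose that $u_L$ is close enough to $u_E$. If $\sum\sigma_x\ge M_L$, flip the spins of $Q^+_L$ one at a time in lexicographic order; otherwise do so in $Q^-_L$. The magnetization moves by steps of size $2$ and ends on the other side of $M_L$, so we can stop when it equals $M_L$.

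The flipped set $A$ is a union of at most $d$ boxes, whence $J(A,A^c)\le C\rho^{d-1}a_L$. Each configuration has at most $CL^d$ preimages under this procedure. By Theorem \ref{mainthm}(ii), the lower limit in \eqref{canonical} is at least $-\F(E)-C\rho^{d-1}$. Let $\rho\to0$.
\end{proof}

We finally describe the minimizers. If $s>1$, or if $s=1$ and $b\ge m$, then $\F(E)=\int_{\partial^*E}\psi(\nu_E)\ud\mathcal H^{d-1}$, with $\psi=\tau$ and $\psi=\beta m^2\varphi^g$ respectively. Suppose that the dilate of volume $v$ of the Wulff shape
\[
\{x\in\R^d:x\cdot\nu\le\psi(\nu)\text{ for all }\nu\in\mathbb S^{d-1}\}
\]
fits in $\Omega$. By Wulff's theorem \cite{FM}, the minimizers are then its translates contained in $\overline\Omega$. For $s=1$ this shape depends neither on the temperature nor on the couplings at bounded distance. If moreover $g\equiv1$, then $\varphi^g\equiv\omega_{d-1}$, the droplet is a ball, and
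\[
\log\mu_L\Big(\sum_{x\in\Omega_L}\sigma_x=M_L\Big)=-(1+o(1))\,\beta m^2\omega_{d-1}\Per(B)\,L^{d-1}\log L,
\]
where $B$ is a ball of volume $v$.

For $s=1$ and $b<m$, $\F$ is a capillarity energy with relative wall coefficient $b/m$. This coefficient reaches its complete wetting value $1$ exactly at $b=m$. For $s<1$ the wall acts at macroscopic distances. If $b=m$ and $g\equiv1$, then $\F$ is $\beta m^2$ times the $s$-fractional perimeter, and by the fractional isoperimetric inequality \cite{FS} the droplet is a ball whenever a ball of volume $v$ fits in $\Omega$.

\end{document}
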